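\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{microtype}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand\arxiv[1]{\href{http://arxiv.org/abs/#1}{arXiv:#1}}
\newcommand\defi[1]{\emph{#1}}
\newcommand\AAA{\mathbb A}
\newcommand\FF{\mathbb F}
\newcommand\GG{\mathbb G}
\newcommand\ZZ{\mathbb Z}
\newcommand\cO{\mathcal O}
\newcommand\X{\mathfrak X}
\newcommand\isom{\cong}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\St{\operatorname{St}}
\newcommand\Mon{\operatorname{Mon}}
\newcommand\Spec{\operatorname{Spec}}

\title{Exotic fundamental groups for dual complexes of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct strictly semistable degenerations of projective surfaces in
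characteristic~$p$ with prescribed dual complexes. As a consequence, the
fundamental group of the dual complex, or equivalently of the Berkovich
analytification of the generic fiber, can contain every finitely presented
group, can be an infinite simple group, and can be an infinite hyperbolic group
with property~(T). More generally, for large~$q$ we realize every amalgam of a
triangle of matrix groups over~$\FF_q$ generated by fixed unipotent
one-parameter subgroups. The degenerations are compactifications of Lang covers
of the family $x_1x_2x_3=t$.
\end{abstract}

\maketitle

The Berkovich analytification of a smooth projective variety with a strictly
semistable model deformation retracts onto the dual complex of the special
fiber~\cite{berkovich}. To ask which complexes are dual complexes is therefore
to ask what the topology of such a variety can be. Curves give all finite
connected graphs~\cite[App.~B]{baker}. Surfaces are constrained by the Hodge
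index theorem, from which Cartwright deduced that their dual complexes are never
homeomorphic to closed surfaces of negative Euler
characteristic~\cite[Thm.~1]{cartwright}. On the side of existence, few
constructions are available. To our knowledge, the infinite fundamental groups
which have been realized all derive from the uniformizations of curves, of
Abelian varieties, and of quotients of Drinfeld's symmetric
spaces~\cite{mumford-curves,mumford-abelian,mustafin}. These give free groups,
free Abelian groups, and cocompact lattices in projective linear groups over
local fields, to which one can apply products and quotients by finite groups of
automorphisms, as in~\cite{allcock-kato}. In this paper, we show that in
positive characteristic the possibilities are far wider.

We fix a prime~$p$ and an algebraic closure~$k$ of~$\FF_p$, and $q$ will always
be a power of~$p$. By a \defi{degeneration} we mean a regular scheme~$\X$, flat
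and projective of relative dimension~$2$ over~$k[[t]]$, whose generic fiber is
smooth and geometrically connected and whose special fiber is a reduced simple
normal crossing divisor. Such a scheme is strictly semistable in the sense used
in~\cite{cartwright}. The vertices, edges, and facets of its dual complex are
the components, double curves, and triple points of the special fiber.

\begin{thm}\label{thm:main}
For every prime~$p$, each of the following holds for the dual complex~$\Delta$
of some degeneration.
\begin{enumerate}
\item Every finitely presented group is isomorphic to a subgroup
of~$\pi_1(\Delta)$.
\item The group $\pi_1(\Delta)$ is infinite and simple.
\item The complex $\Delta$ has a locally $\mathrm{CAT}(-1)$ metric, and
$\pi_1(\Delta)$ is an infinite hyperbolic group with Kazhdan's property~(T).
\end{enumerate}
\end{thm}

Thus, the topological fundamental group of a smooth projective surface
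over~$k((t))$ need not be linear or residually finite, and need not have a
solvable word problem. Part~(3) shows that negative curvature alone does not
prevent a complex from being a dual complex. The first two parts of
Theorem~\ref{thm:main} come from a realization theorem for the following class
of groups. A \defi{one-parameter subgroup} will mean a homomorphism of algebraic
groups $\GG_a\to\GL_n$ defined over~$\FF_p$.

\begin{defn}\label{def:triangle}
A \defi{unipotent triangle} consists of disjoint finite sets $S_1$, $S_2$, $S_3$
and, for each pair $\{i,j\}\subset\{1,2,3\}$, an integer $n_{ij}\geq1$ together
with one-parameter subgroups $u^{ij}_a$ of $\GL_{n_{ij}}$ indexed by
$a\in S_i\cup S_j$. Its \defi{amalgam} $\Gamma(q)$ is the group generated by
symbols $y_a(c)$, for $a\in S_1\cup S_2\cup S_3$ and $c\in\FF_q$, in which, for
each pair $\{i,j\}$, the symbols with $a\in S_i\cup S_j$ are required to satisfy
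all the relations which hold among the matrices $u_a^{ij}(c)$.
\end{defn}

\begin{thm}\label{thm:amalgam}
For any unipotent triangle and all sufficiently large~$q$, the amalgam
$\Gamma(q)$ is the fundamental group of the dual complex of a degeneration.
\end{thm}

No curvature or developability condition is placed on the triangle. One example
of an amalgam is the Kac--Moody group $E_{10}(\FF_q)$, which is the simple group
in Theorem~\ref{thm:main}. Steinberg groups give a much larger family.

\begin{thm}\label{thm:steinberg}
Let $A$ be any non-zero, finitely presented, associative, unital
$\FF_p$-algebra, and let $N\geq8$. For all sufficiently large~$q$, the Steinberg
group $\St_N(A\otimes\FF_q)$ is the fundamental group of the dual complex of a
degeneration. In particular, so is the non-uniform lattice $\SL_N(\FF_q[u])$.
\end{thm}

Behind these results is a construction which prescribes the dual complex itself.
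Three subgroups of a finite group determine a $2$-dimensional coset complex,
whose definition we recall in Section~\ref{sec:coset}. The \defi{degree} of a
matrix $\gamma\in\GL_n(k[x])$, such as a one-parameter subgroup, is the largest
degree of an entry of $\gamma$ or~$\gamma^{-1}$.

\begin{thm}\label{thm:coset}
Let $H_1$, $H_2$, $H_3$ be non-trivial subgroups of $\GL_n(\FF_q)$. Suppose that
each $H_i$ is generated by the images of~$\FF_q$ under one-parameter subgroups
whose degrees add up to at most~$D$. If $q\geq(12pD)^3$, then the coset complex
$\Delta(H_1,H_2,H_3)$ is isomorphic to the dual complex of a degeneration.
\end{thm}

Some lower bound on~$q$ is necessary. In Example~\ref{ex:hyperbolic}, we give a
family of coset complexes to which Theorem~\ref{thm:coset} applies for
large~$q$, but whose member for $q=2$ is a closed hyperbolic surface, and so is
excluded by Cartwright's theorem.

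The generic fibers of our degenerations are birational to components of explicit
finite \'etale covers of a torus, given by equations
\begin{equation*}
F(g)=g\,\gamma_1(x_1^{m_1})\,\gamma_2(x_2^{m_2})\,\gamma_3(x_3^{m_3}),
\qquad x_1x_2x_3=t,
\end{equation*}
where $g\in\GL_n$, the $\gamma_i$ are polynomial matrices, and $F$ raises the
entries of a matrix to the $q$th power. Over affine $3$-space, this is visibly a
semistable family, and its dual complex is a coset complex. The difficulty is
the wild ramification at infinity, which could create new strata in a
compactification. We control it by taking $m_1\ll m_2\ll m_3\ll qm_1$. Then, on
each chart at infinity of a suitable toric threefold, one or two of the three
factors can be removed from the equation without changing the cover.

Several of the ingredients have a history. Nori used pullbacks of the Lang
isogeny along products of root subgroups to construct covers of the affine
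line~\cite{nori}, and equations of the same shape define Deligne--Lusztig
varieties~\cite{deligne-lusztig}. The way in which our covers degenerate is a
$2$-dimensional analogue of Harbater's patching for curves~\cite{harbater}.
Groups generated by root subgroups which pairwise generate finite groups were
studied in connection with property~(T) in~\cite{ershov-jaikin}, and hyperbolic
examples are given in~\cite{cckw}. The corresponding coset complexes include the
high-dimensional expanders of Kaufman and Oppenheim~\cite{kaufman-oppenheim}.

Every finite complex is the dual complex of a simple normal crossing
variety~\cite{kollar}, and every finitely presented group is the fundamental
group of the link of a singularity~\cite{kapovich-kollar}, but those
constructions do not produce fibers of degenerations. Smooth complex projective
varieties can have fundamental groups which are not residually
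finite~\cite{toledo}, and Hu and Wu have recently given infinite ones without
finite quotients~\cite{hu-wu}. These results do not transfer to dual complexes,
whose fundamental groups are only quotients of those of the nearby fibers. Our
method depends on the Frobenius map, and we do not know whether
Theorem~\ref{thm:main} holds in mixed characteristic or in characteristic zero.
We also do not address the conjecture in~\cite{cartwright} that hyperbolic
surfaces are excluded up to homotopy equivalence.

\section{Coset complexes and Lang covers}\label{sec:coset}

Throughout the paper, $i$, $j$, $l$ denote the indices $1$, $2$, $3$ in some
order.

\begin{defn}
Let $H_1$, $H_2$, $H_3$ be subgroups of a finite group. Let $H_{ij}$ be the
subgroup generated by $H_i$ and~$H_j$, and let $H$ be the subgroup generated by
all three. The \defi{coset complex} $\Delta(H_1,H_2,H_3)$ is the
$\Delta$-complex with a facet for each $g\in H$, an edge of type~$i$ for each
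coset $gH_i$, and a vertex of type~$ij$ for each coset $gH_{ij}$, with
incidences given by inclusion.
\end{defn}

The coset complex is connected. The link of a vertex of type~$ij$ is the
connected bipartite graph with vertex set $H_{ij}/H_i\sqcup H_{ij}/H_j$ and edge
set~$H_{ij}$. The following is a standard fact about developments of triangles
of groups; see \cite[II.12.18--21]{bridson-haefliger}.

\begin{lem}\label{lem:fundamental-group}
Let $\Lambda$ be the quotient of the free product $H_{12}*H_{13}*H_{23}$ which
identifies the two copies of each~$H_i$. Then the fundamental group of
$\Delta(H_1,H_2,H_3)$ is isomorphic to the kernel of $\Lambda\to H$.
\end{lem}

\begin{ex}\label{ex:hyperbolic}
Take the free $\FF_p$-algebra on $\xi_1$, $\xi_2$, $\xi_3$, modulo the elements
$\xi_i^2$ and all words of length~$7$. Left multiplication by $u_i(x)=1+x\xi_i$
on this finite-dimensional algebra is a one-parameter subgroup of degree~$1$.
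Let $H_i=u_i(\FF_q)$ and let $\Delta_q$ be the coset complex. Since
$H_{ij}\cap H_{il}=H_i$ and $H_i\cap H_j=1$, it is a simplicial complex.

A product of $m\leq6$ non-trivial elements, taken alternately from $H_i$
and~$H_j$, has a non-zero term of degree~$m$ and so is not the identity.
Therefore, the links of~$\Delta_q$ have no cycles of length less than~$7$. If we
make each facet a hyperbolic triangle with all angles $2\pi/7$, then $\Delta_q$
is locally $\mathrm{CAT}(-1)$ by the link
condition~\cite[II.5]{bridson-haefliger}. When $q=2$, the links are cycles, so
$\Delta_2$ is a closed surface of negative Euler characteristic.
\end{ex}

We now turn to the covers which will have these groups as their monodromy. We
write $G=\GL_n(\FF_q)$. For any commutative $k$-algebra~$B$, we let $F$ be the
ring endomorphism of the $n\times n$ matrices over~$B$ which raises each entry
to the $q$th power.

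\begin{defn}
For $h\in\GL_n(B)$, the \defi{Lang cover} $L(h)$ is the subscheme of~$\GL_n$
over~$B$ defined by $F(g)=gh$. It is a pullback of the Lang isogeny, and so it
is a finite \'etale $G$-torsor over $\Spec B$, with $G$ acting on the left. If
$B=k[x_1,\ldots,x_d]$ and $h(0)=1$, then the fiber of $L(h)$ over the origin
is~$G$. In that case, the \defi{monodromy group} $\Mon(h)\subset G$ is the
stabilizer of the component of $L(h)$ passing through $1\in G$.
\end{defn}

Thus, the components of $L(h)$ meet the fiber over the origin in the cosets
$g\Mon(h)$. Replacing the variables by $p$-power powers of themselves is a
universal homeomorphism of affine space, so it does not change $\Mon(h)$. For
any $c\in\GL_n(B)$, the map $g\mapsto gc$ gives an isomorphism
\begin{equation}\label{eq:conjugation}
L(h)\isom L\bigl(c^{-1}hF(c)\bigr).
\end{equation}

\begin{ex}\label{ex:one-parameter}
If $u$ is a one-parameter subgroup, then $F(u(y))=u(y)u(y^q-y)$. Hence
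$y\mapsto u(y)$ maps the Artin--Schreier cover $y^q-y=x$ of the affine line onto
a component of~$L(u)$. It follows that $\Mon(u)=u(\FF_q)$, and that this
component is totally ramified at infinity.
\end{ex}

\begin{lem}\label{lem:line}
Let $h\in\GL_n(k[x,y])$ with $h(0,0)=1$. For all but finitely many $c\in k$, we
have $\Mon(h(x,cx))=\Mon(h)$.
\end{lem}

\begin{proof}
Let $Z$ be the pullback of the component of $L(h)$ through~$1$ along the
birational map $(x,c)\mapsto(x,cx)$. It is \'etale over the $(x,c)$-plane and
irreducible over the locus $x\neq0$, so it is irreducible. The projection of~$Z$
to the $c$-line has a section, given by $x=0$ and $g=1$. Its generic fiber is
connected and has a rational point, so it is geometrically connected, and thus
all but finitely many closed fibers are connected. Such a fiber is a component
of $L(h(x,cx))$, and it meets $x=0$ in $\Mon(h)$.
\end{proof}

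The next lemma lets us delete a factor which is close to the identity. The other
factors are allowed to have poles, and the pole orders which can be tolerated
grow linearly with~$q$.

\begin{lem}\label{lem:delete}
Let $A\subset B$ be commutative $k$-algebras, with $A$ complete for the
$\delta$-adic topology, where $\delta\in A$. Let $a,b\in\GL_n(B)$, and let
$s\in\GL_n(A)$ be congruent to~$1$ modulo~$\delta$. Set $w=bF(a)$, and suppose
that the product of $\delta^{q-2}$, any entry of~$w$, and any entry of~$w^{-1}$
lies in~$A$. Then $L(asb)\isom L(ab)$ over~$B$.
\end{lem}

\begin{proof}
By \eqref{eq:conjugation} with $c=a$, we have $L(asb)\isom L(sw)$ and
$L(ab)\isom L(w)$. Write $s=1+\delta s_0$. By our hypothesis,
\begin{equation*}
\Phi(y)=s_0+\delta s\cdot\delta^{q-2}\,wF(y)w^{-1}
\end{equation*}
defines a map from the $n\times n$ matrices over~$A$ to themselves. If
$y\equiv y'$ modulo~$\delta^m$, then $\Phi(y)\equiv\Phi(y')$
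modulo~$\delta^{m+1}$, so $\Phi$ has a fixed point~$y$. The matrix
$c=1+\delta y$ is invertible, and
\begin{equation*}
swF(c)w^{-1}=s+\delta^qswF(y)w^{-1}=1+\delta\Phi(y)=c.
\end{equation*}
Thus, $c^{-1}swF(c)=w$, and so $L(sw)\isom L(w)$ by~\eqref{eq:conjugation}.
\end{proof}

\section{Degenerations}\label{sec:degenerations}

In this section, $\gamma_1,\gamma_2,\gamma_3\in\GL_n(k[x])$ are matrices of
degree at most~$D$, such that $\gamma_i(0)=1$ and $H_i=\Mon(\gamma_i)$ is
non-trivial. We assume that $q\geq(12pD)^3$. Let $\mu$ be the smallest power
of~$p$ with $\mu\geq12D$, so that $q\geq\mu^3$, and set $m_i=\mu^{i-1}$. For
$I\subset\{1,2,3\}$, we define
\begin{equation*}
h_I=\prod_{i\in I}\gamma_i(x_i^{m_i}),
\end{equation*}
with the factors in increasing order of~$i$. We write these matrices as $h_i$,
$h_{ij}$, and $h=h_{123}$. The restrictions of~$h$ to the coordinate axes and
planes are the $h_i$ and~$h_{ij}$, and $\Mon(h_i)=H_i$.

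Consider $L(h_i)$ as a cover of the $x_i$-line. The points at infinity of its
smooth compactification are permuted transitively by~$G$, so they have a common
ramification index~$r_i$. Since $H_i$ is non-trivial and $\mathbb P^1$ is simply
connected, $r_i\geq2$. We can therefore choose rational numbers $\theta_{ij}$
such that
\begin{equation}\label{eq:theta}
\theta_{ij}+\theta_{il}=1,\qquad
\tfrac13\leq\theta_{ij}\leq\tfrac23,\qquad
r_i\theta_{ij}\in\ZZ.
\end{equation}

We compactify the fibers of the map $t=x_1x_2x_3$ torically. Let $e_1$, $e_2$,
$e_3$ be the standard basis of the cocharacter lattice, and define the vectors
and cones
\begin{gather*}
d_i=-e_i+\theta_{ij}e_j+\theta_{il}e_l,\\
\sigma_0=\langle e_1,e_2,e_3\rangle,\qquad
\sigma_i=\langle e_j,e_l,d_i\rangle,\qquad
\tau_l=\langle e_l,d_i,d_j\rangle.
\end{gather*}

\begin{lem}\label{lem:fan}
These seven cones are the maximal cones of a fan. The function $t$ defines a
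projective morphism from the corresponding toric threefold~$T$ to~$\AAA^1$.
\end{lem}

\begin{proof}
The $d_i$ lie in the plane $v_1+v_2+v_3=0$. We intersect the cones with the
parallel plane $v_1+v_2+v_3=1$. Then $\sigma_0$ gives a triangle, $\sigma_i$
gives a half-strip attached to one of its sides and lying in the region
$v_i\leq0\leq v_j,v_l$, and $\tau_l$ gives a sector with apex~$e_l$. In the
coordinates $(v_i,v_j)$, the four edges leaving~$e_l$ have directions
\begin{equation*}
(1,0),\quad(0,1),\quad(-1,\theta_{ij}),\quad(\theta_{ji},-1).
\end{equation*}
These occur in this cyclic order, with consecutive angles less than~$\pi$,
because $\theta_{ij}\theta_{ji}<1$. Hence the sectors fill the gaps between the
half-strips, and we have a fan with support $v_1+v_2+v_3\geq0$. In particular,
$t$ is proper.

Let $\psi$ be the function which is linear on each cone, with $\psi(e_i)=0$ and
$\psi(d_i)=1$. It is strictly convex across the wall between $\sigma_0$
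and~$\sigma_i$ because $\psi(d_i)>0$. On~$\sigma_i$ it equals $-v_i$, whose
value at~$d_j$ is $-\theta_{ji}<\psi(d_j)$, so it is also strictly convex across
the wall between $\sigma_i$ and~$\tau_l$. Therefore, $t$ is
projective~\cite[Sec.~7.2]{cls}.
\end{proof}

We write $U_\sigma$ for the affine chart of a cone~$\sigma$, so that
$U_{\sigma_0}=\AAA^3$, and we let $o_i$ be the torus-fixed point
of~$U_{\sigma_i}$. The fiber of~$T$ over $t=0$ has three components, the
closures of the coordinate planes. Listing its torus orbits shows that it is
covered by~$\AAA^3$, the three points~$o_i$, and the three charts~$U_{\tau_l}$.
Since $\ZZ^3$ is the direct sum of $\ZZ e_l$ and the lattice $v_1+v_2+v_3=0$,
the chart $U_{\tau_l}$ is the product of the $t$-line and an affine toric
surface with torus coordinates $x_i$ and~$x_j$.

Let $A_{\sigma_i}$ be the complete local ring of~$T$ at~$o_i$, and let
$A_{\tau_l}$ be the $t$-adic completion of the coordinate ring of~$U_{\tau_l}$.
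In either case, we let $B_\sigma$ be the localization of~$A_\sigma$ in which all
monomials are inverted.

\begin{lem}\label{lem:comparison}
We have $L(h)\isom L(h_i)$ over $B_{\sigma_i}$, and $L(h)\isom L(h_{ij})$
over~$B_{\tau_l}$.
\end{lem}

\begin{proof}
Let $\sigma$ be one of these six cones, and let $j$ be an index with
$d_j\notin\sigma$. It suffices to show that $L(h_I)\isom L(h_{I\setminus\{j\}})$
over $B_\sigma$ whenever $j\in I$.

The monomial $x_j$ has positive order along each~$d_i$ with $i\neq j$. If
$\sigma=\sigma_i$, it follows that $x_j$ is in the maximal ideal of~$A_\sigma$.
If $\sigma=\tau_j$, it follows that $x_j/t$ is regular on~$U_\sigma$. In both
cases, $A_\sigma$ is complete for the $\delta$-adic topology, where
$\delta=x_j^{m_j}$.

Write $h_I=asb$ with $s=\gamma_j(\delta)$, and let $w=bF(a)$. The entries of $w$
and~$w^{-1}$ are polynomials in the variables $x_i$ with $i\neq j$. Their degree
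in~$x_i$ is at most $Dm_i$ if $i>j$, and at most $Dqm_i$ if $i<j$. Since
$q\geq\mu^3$, both bounds are at most $Dqm_j/\mu\leq qm_j/12$. Among the three
variables, only $x_i$ has a pole along~$d_i$, and its order is~$-1$. So, for
$i\neq j$, every monomial in the product of~$\delta^{q-2}$, an entry of~$w$, and
an entry of~$w^{-1}$ has order along~$d_i$ at least
\begin{equation*}
(q-2)m_j\theta_{ij}-\frac{qm_j}{6}\;\geq\;\frac{(q-2)m_j}{3}-\frac{qm_j}{6}
\;\geq\;0.
\end{equation*}
These monomials also have non-negative order along $e_1$, $e_2$, $e_3$, and so
they are regular on~$U_\sigma$. Lemma~\ref{lem:delete} now applies.
\end{proof}

Let $W$ be the normalization of~$T$ in the cover $L(h)\to\AAA^3$. It is finite
over~$T$ and possibly disconnected, and it agrees with $L(h)$ over~$\AAA^3$.

\begin{lem}\label{lem:local}
The threefold $W$ has the following local structure.
\begin{enumerate}
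\item At any point over~$o_i$, its complete local ring is $k[[z,y_j,y_l]]$,
where $x_iz^{r_i}$ is a unit, $x_j=z^{r_i\theta_{ij}}y_j$, and
$x_l=z^{r_i\theta_{il}}y_l$. In particular, $t$ is a unit times $y_jy_l$.
\item Over $U_{\tau_l}$, its $t$-adic completion is isomorphic to that of
$Y_l\times\Spec k[t]$, for some normal affine surface~$Y_l$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $T$ is excellent, the morphism $\Spec A_\sigma\to T$ is regular. Hence
$W\times_T\Spec A_\sigma$ is normal, and it is the normalization of
$\Spec A_\sigma$ in the restriction of $L(h)$ to~$B_\sigma$. The same holds for
any other Lang cover of~$\AAA^3$. By Lemma~\ref{lem:comparison}, we may
therefore replace $h$ by~$h_i$ in~(1) and by~$h_{ij}$ in~(2). Part~(2) follows,
because $h_{ij}$ only involves the coordinates on the surface factor
of~$U_{\tau_l}$.

For~(1), let $\cO$ be the semilocal ring of the points at infinity of the
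compactification of the curve~$L(h_i)$. Let $z$ generate its Jacobson radical,
so that $x_iz^{r_i}$ is a unit of~$\cO$, and define $y_j$ and~$y_l$ by the
formulas in the statement. The coordinate ring of $U_{\sigma_i}$ is spanned by
the monomials $x_i^ax_j^bx_l^c$ with $b,c\geq0$ and
$a\leq b\theta_{ij}+c\theta_{il}$. Such a monomial is a unit of~$\cO$ times
\begin{equation*}
z^{r_i(b\theta_{ij}+c\theta_{il}-a)}y_j^by_l^c,
\end{equation*}
and so it lies in the regular ring $\cO[y_j,y_l]$. Conversely, $y_j^{r_i}$ is a
unit of~$\cO$ times $x_i^{r_i\theta_{ij}}x_j^{r_i}$, which is regular
on~$U_{\sigma_i}$, and similarly for~$y_l$. Thus, after localizing at
$x_i=\infty$, the normalization of~$U_{\sigma_i}$ in $L(h_i)$ is
$\Spec\cO[y_j,y_l]$. The points over~$o_i$ are those where $z=y_j=y_l=0$, which
proves~(1).
\end{proof}

\begin{prop}\label{prop:degeneration}
We have $\Mon(h_{ij})=H_{ij}$, and $\Delta(H_1,H_2,H_3)$ is the dual complex of
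a degeneration. For any choice of the numbers in~\eqref{eq:theta}, the
degeneration can be chosen so that each double curve of type~$i$ has
self-intersection $-\theta_{ij}|H_i|$ in the component of type~$ij$ which
contains it.
\end{prop}

\begin{proof}
We first resolve the singularities of $W'=W\times_{\AAA^1}\Spec k[[t]]$. Each
surface $Y_l$ has a resolution $\widetilde Y_l$ which is the blow-up of an ideal
$\mathfrak a_l$ supported at its finitely many singular points~\cite{lipman}. By
Lemma~\ref{lem:local}(2), there is a morphism
\begin{equation*}
\Spec\,\bigl(\cO(Y_l)/\mathfrak a_l\bigr)[[t]]\longrightarrow W'.
\end{equation*}
Its source is finite over $k[[t]]$ and it is a closed immersion modulo~$t$, so
it is a closed immersion. The three resulting subschemes are disjoint. On the
special fiber, they lie over the smooth locus of the divisor $t=0$ in~$T$, and
outside of~$\AAA^3$. Let $\X'$ be the blow-up of~$W'$ along them, which is
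projective over~$k[[t]]$. Blowing up commutes with flat base change, so the
$t$-adic completion of~$\X'$ over $U_{\tau_l}$ is that of
$\widetilde Y_l\times\Spec k[t]$.

At each closed point of the special fiber, $\X'$ is now regular and $t$ is a
unit times a product of distinct members of a regular system of parameters. This
holds over $\AAA^3$ because $L(h)$ is \'etale, over $o_i$ by
Lemma~\ref{lem:local}(1), and over $U_{\tau_l}$ by the previous paragraph.
Moreover, distinct branches of the special fiber through a point map to distinct
components of the special fiber of~$T$. So the special fiber is a reduced simple
normal crossing divisor. By properness, $\X'$ is regular and its generic fiber
is smooth.

The same local descriptions show that each component, double curve, and triple
point meets the preimage of~$\AAA^3$. These strata are therefore the closures of
the components of the restrictions of $L(h)$ to the coordinate planes, the
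coordinate axes, and the origin. They are indexed by the cosets of
$\Mon(h_{ij})$, the cosets of~$H_i$, and the elements of~$G$, respectively, and
containment of strata is reverse containment of cosets.

Next, let $Y$ be a component over the $(x_i,x_j)$-plane, and let $C\subset Y$ be
a double curve over the $x_i$-axis. The map from~$C$ to the projective
$x_i$-line has degree~$|H_i|$, so $C$ has $|H_i|/r_i$ points at infinity. Near
the rest of~$C$, the divisor of the rational function $x_j$ on~$Y$ is
exactly~$C$. Near a point at infinity, it is $C$ plus $r_i\theta_{ij}$ times the
transverse curve $z=0$, by Lemma~\ref{lem:local}(1). A principal divisor has
degree zero on~$C$, and so
\begin{equation*}
C^2=-\frac{|H_i|}{r_i}\,r_i\theta_{ij}=-\theta_{ij}|H_i|.
\end{equation*}

The curve $C$ meets the other double curves of~$Y$ transversally in $|H_i|$
points. If $E$ is the sum of the curves in the connected component of the double
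locus of~$Y$ containing~$C$, then $E\cdot C=(1-\theta_{ij})|H_i|>0$. The same
holds for the curves of type~$j$, and so $E^2>0$. By the Hodge index theorem,
$Y$ cannot contain two disjoint divisors of positive self-intersection, so its
double locus is connected. On the other hand, the connected components of the
double locus correspond to the cosets of $H_{ij}$ in $\Mon(h_{ij})$. Therefore,
$\Mon(h_{ij})=H_{ij}$.

It follows that the connected component of the dual complex containing the facet
$1\in G$ is $\Delta(H_1,H_2,H_3)$. Since $\X'$ is proper over a complete local
ring, this component comes from a connected component~$\X$ of~$\X'$. The special
fiber of~$\X$ is reduced and connected, so its generic fiber is geometrically
connected, and $\X$ is the required degeneration.
\end{proof}

In the terminology of~\cite{cartwright}, the two structure constants on an edge
of type~$i$ are $\theta_{ij}|H_i|$ and $\theta_{il}|H_i|$. Their sum is the
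number of facets containing the edge, as the triple point formula requires.

\section{Steinberg groups}

For a ring~$R$ and $N\geq3$, the \defi{Steinberg group} $\St_N(R)$ has
generators $x_{\alpha\beta}(a)$, for distinct $\alpha,\beta\in\{1,\ldots,N\}$
and $a\in R$. They are additive in~$a$ and satisfy
\begin{align*}
[x_{\alpha\beta}(a),x_{\gamma\delta}(b)]&=1
&&\text{if $\beta\neq\gamma$ and $\alpha\neq\delta$,}\\
[x_{\alpha\gamma}(a),x_{\gamma\beta}(b)]&=x_{\alpha\beta}(ab)
&&\text{if $\alpha\neq\beta$,}
\end{align*}
where $[x,y]=xyx^{-1}y^{-1}$. The group maps to $\GL_N(R)$ by sending
$x_{\alpha\beta}(a)$ to the elementary matrix $E_{\alpha\beta}(a)$. This map is
injective on the subgroup generated by the $x_{\alpha\beta}(a)$ with
$\alpha<\beta$. Conjugation by the element
$w_\alpha=x_{\alpha,\alpha+1}(1)x_{\alpha+1,\alpha}(-1)x_{\alpha,\alpha+1}(1)$
permutes the generators in the same way as its image permutes the elementary
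matrices~\cite[Secs.~5 and~9]{milnor}.

We use two classical presentations over finite fields. The first is Steinberg's
theorem that $\St_N(\FF_q)=\SL_N(\FF_q)$~\cite[Sec.~6]{steinberg}. The second is
the Curtis--Tits theorem~\cite[Sec.~2.9]{gls}. For $q\geq4$, it says that a
simply connected, simply laced Chevalley group over~$\FF_q$ is generated by the
copies of $\SL_2(\FF_q)$ attached to the nodes of its Dynkin diagram, subject
only to the relations involving at most two nodes.

\begin{prop}\label{prop:steinberg}
Let $A$ and $N$ be as in Theorem~\ref{thm:steinberg}. There is a unipotent
triangle whose amalgam is $\St_N(A\otimes\FF_q)$ for all $q\geq4$.
\end{prop}

\begin{proof}
Choose a finite presentation of~$A$, and let $V_0\subset A$ be the span of the
words in the generators of length at most~$m$, where $m\geq1$ bounds the degrees
of the relations. Then $V_0$ is finite-dimensional and contains~$1$, and $A$ is
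presented by the relations of degree at most~$2$ among the elements of~$V_0$.
Set $R=A\otimes\FF_q$ and $V=V_0\otimes\FF_q$. Since $V$ contains~$\FF_q$, the
ring~$R$ is the quotient of the free non-unital ring on the set~$V$ by the
relations of degree at most~$2$ which hold in~$R$.

For $i=1,2,3$, let $K_i\subset\St_N(R)$ be generated by the elements
\begin{enumerate}
\item[(a)] $x_{\alpha\beta}(c)$, for $\alpha<\beta$ and $c\in\FF_q$,
\item[(b)] $x_{\alpha\beta}(v)$, for $\beta-\alpha\geq3$ and $v\in V$,
\item[(c)] $x_{\alpha+1,\alpha}(c)$, for $\alpha\equiv i\pmod3$ and $c\in\FF_q$.
\end{enumerate}
Let $K_{ij}$ be generated by $K_i$ and~$K_j$. Divide $\{1,\ldots,N\}$ into
blocks by cutting after each index congruent to~$l$ modulo~$3$. The blocks have
size at most~$3$, so the generators of~$K_{ij}$ map to block upper triangular
matrices whose diagonal blocks have entries in~$\FF_q$.

We claim that $K_{ij}$ injects into $\GL_N(R)$. Let $M$ be generated by the
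$x_{\alpha\beta}(c)$ with $c\in\FF_q$ and $\alpha,\beta$ in the same block, and
let $U$ be generated by the $x_{\alpha\beta}(a)$ with $a\in R$ and $\alpha$ in
an earlier block than~$\beta$. Then $M$ normalizes~$U$, and $K_{ij}\subset MU$.
Both $M$ and $U$ inject into $\GL_N(R)$, and their images intersect trivially,
which proves the claim.

The block upper triangular matrices whose $d$th block diagonal has entries
in~$V_0^d$, where $V_0^0=\FF_p$, form a finite-dimensional $\FF_p$-algebra. The
group $K_{ij}$ acts faithfully by left multiplication on the tensor product of
this algebra with~$\FF_q$. Letting $v$ run over a basis of~$V_0$, the generators
(a)--(c) thus define a unipotent triangle which does not depend on~$q$. Its
amalgam~$\Gamma$ is obtained by gluing the $K_{ij}$ along the~$K_i$, and there
is a natural map $\phi\colon\Gamma\to\St_N(R)$. We write $y_{\alpha\beta}(v)$
for the generators (a)--(c), regarded as elements of~$\Gamma$. We will construct
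an inverse to~$\phi$.

Any two of the standard copies of $\SL_2(\FF_q)$ lie in a common~$K_{ij}$, so
the Curtis--Tits theorem gives a homomorphism
$\rho\colon\SL_N(\FF_q)\to\Gamma$. It sends $E_{\alpha\beta}(c)$ to
$y_{\alpha\beta}(c)$ for the generators of types (a) and~(c), since those of
type~(a) are iterated commutators of the $y_{\alpha,\alpha+1}(c)$ in~$K_1$. The
images of the~$w_\alpha$ generate the group of signed permutation matrices of
determinant~$1$. Whenever such a matrix~$w$ conjugates $E_{1N}(v)$ to
$E_{\alpha\beta}(v')$, with $v\in V$, we set
\begin{equation*}
X_{\alpha\beta}(v')=\rho(w)\,y_{1N}(v)\,\rho(w)^{-1}.
\end{equation*}
This is well-defined. Indeed, the subgroup fixing the indices $1$ and~$N$ is
generated by $w_2,\ldots,w_{N-2}$ and the~$w_\alpha^2$. Each of these lies in
some~$K_i$, and so acts on $y_{1N}(v)$ as it does on $E_{1N}(v)$.

We have $\phi(X_{\alpha\beta}(v))=x_{\alpha\beta}(v)$, and
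$X_{\alpha\beta}(c)=\rho(E_{\alpha\beta}(c))$ for $c\in\FF_q$. If
$\beta-\alpha\geq3$, then we can move $(\alpha,\beta)$ to $(1,N)$ one step at a
time by conjugating with $w_{\alpha-1}$ or~$w_\beta$. Each step takes place in
some~$K_i$, so $X_{\alpha\beta}(v)=y_{\alpha\beta}(v)$. In particular, the
$X_{\alpha\beta}(v)$ generate~$\Gamma$. Moreover, a relation among elementary
matrices with entries in~$V$ holds for the corresponding $X_{\alpha\beta}(v)$ if
some permutation of the indices makes $\beta-\alpha\geq3$ for all the pairs
involved, because then it can be conjugated into~$K_1$. Moving the indices to
the positions $1,2,7,8$ or $1,4,5,8$, we obtain the following for $v,v'\in V$.
\begin{enumerate}
\item[(R1)] $X_{\alpha\beta}(v)$ commutes with $X_{\gamma\delta}(v')$ if
$\beta\neq\gamma$ and $\alpha\neq\delta$.
\item[(R2)] The commutator $[X_{\alpha\gamma}(v),X_{\gamma\beta}(v')]$ does not
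depend on~$\gamma$. We denote it by $X_{\alpha\beta}(vv')$, where $vv'$ is a
formal word.
\item[(R3)] If a sum of words of length $1$ or~$2$, with signs, vanishes in~$R$,
then the corresponding product of elements $X_{\alpha\beta}(\cdot)^{\pm1}$ is
trivial.
\end{enumerate}

The rest of the proof is a commutator induction of the kind used by Krsti\'c and
McCool~\cite{krstic-mccool}. We define $X_{\alpha\beta}(f)$ for all non-empty
words~$f$ in the alphabet~$V$ in such a way that
\begin{equation}\label{eq:commutator}
[X_{\alpha\gamma}(f),X_{\gamma\beta}(f')]=X_{\alpha\beta}(ff')
\end{equation}
for distinct $\alpha$, $\beta$, $\gamma$. Suppose that this has been done for
words of length at most~$m$, where $m\geq2$. Then (R1) holds for any two such
words. To see this, write one of the two elements as a commutator, using an
index outside of $\{\alpha,\beta,\gamma,\delta\}$, and induct on the total
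length. Now consider a word $ff'f''$ of length $m+1$, with three non-empty
factors, and distinct indices $\alpha$, $\beta$, $\gamma$, $\delta$. Put
\begin{equation*}
a=X_{\alpha\gamma}(f),\qquad b=X_{\gamma\delta}(f'),\qquad
c=X_{\delta\beta}(f''),
\end{equation*}
so that $d=[a,b]=X_{\alpha\delta}(ff')$ and $e=[b,c]=X_{\gamma\beta}(f'f'')$.
By~(R1), $a$ commutes with~$c$, and $e$ commutes with $c$ and~$d$. Therefore,
$aea^{-1}=[db,c]=e[d,c]$, and so $[a,e]=[d,c]$. In other words, two candidates
for the left-hand side of~\eqref{eq:commutator} agree whenever they use
different middle indices and split the word at different places. There are at
least three middle indices and at least two places, so all the candidates agree,
and this completes the induction.

By (R1), each $X_{\alpha\beta}$ extends additively to the free non-unital ring
on~$V$. Identity~\eqref{eq:commutator} remains true, because its right-hand side
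commutes with both entries of the commutator. Hence the elements killed by every
$X_{\alpha\beta}$ form a two-sided ideal, which contains the defining relations
of~$R$ by~(R3). We obtain a surjection $\St_N(R)\to\Gamma$ whose composition
with~$\phi$ is the identity, and so $\phi$ is an isomorphism.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:coset}]
By Proposition~\ref{prop:degeneration}, it suffices to write each $H_i$ as
$\Mon(\gamma_i)$, where $\gamma_i$ has degree at most~$D$ and $\gamma_i(0)=1$.
Let $u_1,\ldots,u_s$ be the one-parameter subgroups given for~$H_i$, omitting
any which are trivial on~$\FF_q$. We show by induction on~$m$ that the group
generated by $u_1(\FF_q),\ldots,u_m(\FF_q)$ is the monodromy group of a product
\begin{equation*}
\gamma(x)=u_1(c_1x)\cdots u_m(c_mx)
\end{equation*}
with $c_1,\ldots,c_m\in k$. Any such product has degree at most~$D$. The case
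$m=1$ is Example~\ref{ex:one-parameter}. For the inductive step, apply
Proposition~\ref{prop:degeneration} to the triple $(\gamma,u_{m+1},u_{m+1})$. It
shows that the monodromy group of $\gamma(x)u_{m+1}(y)$ is generated by
$\Mon(\gamma)$ and $u_{m+1}(\FF_q)$. By Lemma~\ref{lem:line}, the same is true
of $\gamma(x)u_{m+1}(c_{m+1}x)$ for general~$c_{m+1}$.
\end{proof}

Lemma~\ref{lem:fundamental-group} only produces subgroups of finite index in
amalgams, and an amalgam may have no finite quotients at all. To realize
$\Gamma(q)$ itself, we enlarge the triangle so that its amalgam becomes
$\Gamma(q)\times\SL_n(\FF_q)$.

\begin{proof}[Proof of Theorem~\ref{thm:amalgam}]
Let $V_l=\FF_q^{n_{ij}}$, and let $G_{ij}\subset\GL(V_l)$ be generated by the
matrices $u^{ij}_a(c)$. We identify $V_1\oplus V_2\oplus V_3$ with $\FF_q^n$,
where $n\geq3$. For $a\in S_i$, let $U_a$ be the one-parameter subgroup of
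$\SL_n$ which acts by $u_a^{ij}$ on~$V_l$, by $u_a^{il}$ on~$V_j$, and trivially
on~$V_i$.

Let $P_i\subset\SL_n(\FF_q)$ be the subgroup acting as the identity on
$V_j\oplus V_l$. It is generated by the elementary matrices $E_{\alpha\beta}(c)$
whose column index~$\beta$ belongs to~$V_i$. Likewise, $P_i$ and $P_j$ together
generate the subgroup $P_{ij}$ acting as the identity on~$V_l$. We define $H_i$
to be generated by $P_i$ and the groups $U_a(\FF_q)$ for $a\in S_i$. Then
$H=\SL_n(\FF_q)$. The group $H_{ij}$ preserves~$V_l$, and restriction to~$V_l$
gives an exact sequence
\begin{equation*}
1\to P_{ij}\to H_{ij}\to G_{ij}\to1.
\end{equation*}
The one-parameter subgroups which generate the $H_i$ do not depend on~$q$. So,
for large~$q$, Theorem~\ref{thm:coset} gives a degeneration with dual complex
$\Delta=\Delta(H_1,H_2,H_3)$.

Let $\Lambda$ be as in Lemma~\ref{lem:fundamental-group}, and let
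$P\subset\Lambda$ be generated by $P_1$, $P_2$, $P_3$. The group $H_i$
normalizes $P_{ij}$ and~$P_{il}$, which together generate~$P$, so $P$ is normal
in~$\Lambda$. The quotient $\Lambda/P$ is obtained from the free product of the
$G_{ij}$ by identifying $u_a^{ij}(c)$ with $u_a^{il}(c)$ for $a\in S_i$. That
is, $\Lambda/P=\Gamma(q)$.

Each Steinberg relation among the $E_{\alpha\beta}(c)$ involves at most two
column indices. It therefore holds in one of the groups~$P_{ij}$, and hence
in~$P$. By Steinberg's theorem, we get a surjection $\SL_n(\FF_q)\to P$, whose
composition with $P\to H$ is the identity. Thus, $P$ maps isomorphically
onto~$H$, and so the kernel of $\Lambda\to H$ maps isomorphically onto
$\Lambda/P$. By Lemma~\ref{lem:fundamental-group},
$\pi_1(\Delta)\isom\Gamma(q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:steinberg}]
The first statement follows from Proposition~\ref{prop:steinberg} and
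Theorem~\ref{thm:amalgam}. For the second, take $A=\FF_p[u]$ and use the
isomorphism $\St_N(\FF_q[u])\isom\SL_N(\FF_q[u])$~\cite{silvester}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (1), we use the existence of a finitely presented acyclic group~$Q$ which
contains every finitely presented group~\cite{bdm,bridson}. Its group algebra
over~$\FF_p$ is finitely presented. So, by Theorem~\ref{thm:steinberg}, it
suffices to embed $Q$ in $\St_8(R)$, where $R=\FF_q[Q]$.

Let $\Sigma$ be the image of $\St_7(R)$ in $\St_8(R)$, and let $\overline\Sigma$
be its image in $\GL_8(R)$. The two subgroups generated by the $x_{\alpha8}(a)$
and by the $x_{8\alpha}(a)$ are normalized by~$\Sigma$ and inject into
$\GL_8(R)$, so they commute with the kernel of $\Sigma\to\overline\Sigma$. Since
they generate $\St_8(R)$, this kernel is central. As $Q$ is perfect, Whitehead's
lemma shows that $g\mapsto\operatorname{diag}(g,1,\ldots,1)$ embeds $Q$
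in~$\overline\Sigma$. Every central extension of an acyclic group splits, so
this embedding lifts to~$\Sigma$.

For (2), consider the Dynkin diagram~$E_{10}$. Deleting any node of its affine
subdiagram~$E_9$ leaves a diagram of finite type. Color the nodes with three
colors, each of which occurs in~$E_9$. Then the nodes of any two colors span a
diagram of finite type, and we fix a faithful representation of the
corresponding simply connected Chevalley group over~$\FF_p$. Taking $S_i$ to be
the set of simple roots of color~$i$ and their negatives, the root subgroups
form a unipotent triangle.

By the Curtis--Tits theorem, its amalgam is generated by the ten copies of
$\SL_2(\FF_q)$, subject to the relations involving at most two of them. This is
a presentation of the simply connected Kac--Moody group $E_{10}(\FF_q)$, by
\cite{abramenko-muhlherr} or \cite[Cor.~3]{allcock-carbone}. That group is
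infinite and perfect, and its center is trivial because the Cartan matrix has
determinant~$-1$. Its Weyl group is irreducible, infinite, and not affine, so it
is simple for $q\geq10$ by the theorem of Caprace and
R\'emy~\cite{caprace-remy}. Now apply Theorem~\ref{thm:amalgam}.

For (3), take the complex $\Delta_q$ of Example~\ref{ex:hyperbolic}, with
$q\geq(12p)^3$. It is the dual complex of a degeneration by
Theorem~\ref{thm:coset}. Being locally $\mathrm{CAT}(-1)$, it is aspherical, and
its fundamental group is hyperbolic and torsion-free. Each edge lies in $q$
facets, so the sum of all the facets, oriented by the types of their vertices,
is a non-zero $2$-cycle modulo~$p$. Thus, $\Delta_q$ is not contractible, and
its fundamental group is infinite.

Finally, we deduce property~(T) from the Hodge index theorem. Fix a pair
$\{i,j\}$ and apply Proposition~\ref{prop:degeneration} to $u_1$, $u_2$, $u_3$.
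The ramification indices are all equal to~$q$ by Example~\ref{ex:one-parameter},
so in~\eqref{eq:theta} we may choose $\theta_{ij}=\theta_{ji}=\theta$ with
$\frac13\leq\theta<\frac12$. The intersection matrix of the double curves on a
component of type~$ij$ is then the adjacency matrix of the link, minus
$\theta q$ times the identity. It has at most one positive eigenvalue, so the
second largest eigenvalue of this $q$-regular graph is less than~$q/2$. The
complex $\Delta_q$ does not depend on the choice of~$\theta$, and so this bound
holds for the links of all three types. A finite $2$-dimensional simplicial
complex whose links are connected, with normalized spectral gap greater
than~$\frac12$, has a fundamental group with
property~(T)~\cite{ballmann-swiatkowski,zuk}.
\end{proof}

\end{document}
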